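\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\HH}{\mathbb{H}^n}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\GG}{\mathfrak{G}}
\newcommand{\Cr}{\mathrm{Cr}}

\title[Hantzsche--Wendt cusps in all even dimensions]{One-cusped hyperbolic manifolds \\ and rational homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every even $n\geq 4$ we construct a finite-volume hyperbolic $n$-manifold, possibly non-orientable, with a single cusp whose section is a Hantzsche--Wendt manifold, and hence a rational homology sphere. We also show that every closed flat manifold with holonomy $(\Z/2)^k$ is the section of all cusps of a hyperbolic manifold with at most two cusps, which is orientable if the flat manifold is.

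The main tool is a cancellation theorem for cusp sections. Its proof also produces closed hyperbolic manifolds with rational holonomy in every dimension $n\geq 3$.
\end{abstract}

\maketitle

\section{Introduction}

Each end of a complete finite-volume hyperbolic $n$-manifold $\M$ is a cusp, whose section is a closed flat $(n-1)$-manifold, well defined up to similarity. We write $\partial\M$ for the disjoint union of these sections. Every closed flat manifold is diffeomorphic to a component of some $\partial \M$ \cite{LR2,McR}. Farrell and Zdravkovska \cite{FZ} asked whether it can be the whole of $\partial\M$, and Long and Reid \cite{LR} showed that this may fail if $\M$ is required to be orientable.

A \emph{Hantzsche--Wendt manifold} is a closed orientable flat $d$-manifold with holonomy $(\Z/2)^{d-1}$. Such manifolds exist for all odd $d\geq3$ and are rational homology spheres \cite{Sz}. Answering a question from \cite{GM}, Ferrari, Kolpakov and Slavich \cite{FKS} built an orientable hyperbolic $4$-manifold with $24$ cusps, all with Hantzsche--Wendt section. Rizzi \cite{Ri} and Chen and Rizzi \cite{CR} later realised every flat $3$-manifold as the section of all cusps of a cusp-transitive $4$-manifold. The first one-cusped $4$-manifolds, with toric section, are due to Kolpakov and Martelli \cite{KM}.

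We obtain Hantzsche--Wendt cusps in every possible dimension, and with the least possible number of cusps.

\begin{thm}\label{thm:one}
For every even $n\geq4$ there is a finite-volume hyperbolic $n$-manifold with exactly one cusp, whose section is a Hantzsche--Wendt manifold.
\end{thm}

A flat manifold has zero Euler characteristic, so no cusp section is a rational homology sphere when $n$ is odd. We do not claim that the manifolds of Theorem~\ref{thm:one} are orientable. Allowing a second cusp gives orientability, and lets us prescribe the section.

\begin{thm}\label{thm:two}
Let $\E$ be a closed connected flat manifold of dimension $d\geq2$ whose holonomy is an elementary abelian $2$-group.
\begin{enumerate}
\item There is a connected finite-volume hyperbolic $(d+1)$-manifold with one or two cusps, each with section diffeomorphic to $\E$. It is orientable if $\E$ is.
\item If $\E$ double covers a flat manifold whose holonomy is also an elementary abelian $2$-group, then $\E$ is diffeomorphic to the section of a one-cusped hyperbolic manifold, possibly non-orientable.
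\end{enumerate}
\end{thm}

Thus the main theorem of \cite{FKS} holds for \emph{every} Hantzsche--Wendt manifold in \emph{every} dimension, with at most two cusps in place of $24$. By \cite[Theorem 1.2]{GM}, the Laplacian on $j$-forms on these examples has purely discrete spectrum for all $2\leq j\leq n-2$.

In high dimensions a one-cusped manifold cannot be arithmetic \cite{St}. The following result allows us to work with arithmetic manifolds nonetheless, because their cusps can be subtracted.

\begin{thm}\label{thm:cancel}
Let $\M_1$ and $\M_2$ be finite disjoint unions of cusped arithmetic hyperbolic $n$-manifolds, $n\geq3$. Suppose that $\partial\M_2$ is similar, component by component, to $\partial\M_1\sqcup\E$. Then $\E=\partial\M$ for some finite-volume hyperbolic manifold $\M$, possibly disconnected. If the $\M_i$ are oriented and the similarities preserve orientation, then $\M$ is oriented.
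\end{thm}

\subsection*{Outline of the paper}
In Section~\ref{sec:prelim} we cubulate arithmetic lattices using walls that stay out of the cusps, and build covers from these walls. Theorem~\ref{thm:cancel} is proved in Section~\ref{sec:cancel}. In Section~\ref{sec:colour} we colour right-angled polyhedra with infinitely many facets to obtain relations between cusp sections, and deduce Theorem~\ref{thm:two}. One further colouring, given in Section~\ref{sec:construct}, yields Theorem~\ref{thm:one}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $n=d+1\geq3$. Manifolds and covers may be disconnected. An embedding of a subset of a hyperbolic manifold is an isometric embedding of a neighbourhood of it. Before cutting along the frontier of a set, we tacitly thicken the set slightly to make the frontier smooth.

\subsection{Arithmetic lattices}
Let $q$ be a positive definite integral form in $d$ variables, and let $G=\mathrm{O}^+(q(x)-yz)$. This is the isometry group of the upper half-space $\HH$ over $(\R^d,q)$. The non-uniform arithmetic lattices are, up to conjugacy, those commensurable with some $G(\Z)$. Their cusp points form the set $\Q^d\cup\{\infty\}$. The group $G(\Q)$ commensurates $G(\Z)$, is dense in $G$, and is transitive on cusp points. We write $P_u$ for the stabiliser of a cusp point $u$ in the lattice at hand. The \emph{thick part} of $\HH$ is the complement of an invariant family of disjoint open horoballs at the cusp points.

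\begin{lemma}\label{lem:match}
If two arithmetic manifolds have cusps with similar sections, then their groups can be conjugated so as to be commensurable and to have the same group $P_\infty$, representing these cusps.
\end{lemma}

\begin{proof}
Use the similarity to identify the two cusp groups with one group $P$. The two rational affine structures on $\R^d$ have the same translations, namely the rational span of those in $P$. Hence the two forms $q$ are rational multiples of each other. Since $P$ preserves both structures, their origins differ by a vector which is rational modulo the fixed space of the holonomy. A translation commuting with $P$ therefore makes the structures equal.
\end{proof}

Geometrically finite subgroups of these lattices are separable \cite{BHW}. They are the relatively quasiconvex subgroups, and the intersection of two of them is geometrically finite \cite{Hr}. By the theorem of Minasyan and Mineh \cite[Theorem 1.8]{MM} we then have the following.
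\begin{enumerate}
\item[(S)] \emph{In a non-uniform arithmetic lattice, a product $J_1J_2\cdots J_s$ of geometrically finite subgroups is closed in the profinite topology.}
\end{enumerate}
In particular, a finite union of sets $J_1\gamma_1J_2\gamma_2J_3$ which does not contain $1$ is disjoint from some normal subgroup of finite index.

\subsection{Walls that avoid the cusps}

\begin{lemma}\label{lem:wall}
There is an open set $O\subset\HH$ such that $O$ and its complement each contain a half-space, and some convex cocompact subgroup of $G(\Z)$ preserves $O$ and acts cocompactly on its frontier $\partial O$.
\end{lemma}

\begin{proof}
\emph{A sparse arrangement.} For one cusp point in each $G(\Z)$-orbit, choose $d$ hyperplanes $v^\perp$ through it, with $v$ integral and with independent normal directions. Let $\Gamma$ be the principal congruence subgroup of a prime level $p$ exceeding all the numbers $2(v,v)$. The $G(\Z)$-translates of these hyperplanes form finitely many $\Gamma$-orbits $\mathcal H_1,\dots,\mathcal H_k$.

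For $\gamma\in\Gamma$, the inequality $|(\gamma v,v)|\leq(v,v)$ forces $(\gamma v,v)=(v,v)$. So the members of $\mathcal H_i$ are disjoint and invariantly co-oriented, and those through a common cusp point have the same co-orientation. As in \cite{Mi}, counting crossings gives a homomorphism $\varphi_i\colon\Gamma\to\Z$ and a function $\ell\colon\mathcal H_i\to\Z$ with $\ell(\gamma\Sigma)=\ell(\Sigma)+\varphi_i(\gamma)$. If a member of $\mathcal H_i$ passes through $u$, then $\varphi_i(P_u)\neq0$.

Take invariant disjoint horoballs which meet only the hyperplanes through their centres. Fix a large $R$, and shrink the horoballs by $R+1$ to get a family $\mathcal B$. Call two members of $\mathcal H_i$ \emph{close} if they meet a common $R$-ball centred outside $\bigcup\mathcal B$. There are finitely many orbits of close pairs. Hence their values of $\ell$ differ by less than some integer $L$, and by (S) they lie in different orbits of a finite-index subgroup $\Gamma_1\lhd\Gamma$.

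Number the $\Gamma_1$-orbits in $\mathcal H_i$. Choose a large prime $p'$, and keep from the $j$-th orbit only the hyperplanes with $\ell\equiv jL \pmod{p'}$. Doing this for all $i$ gives an arrangement $\mathcal A$ which has no close pairs and is invariant under a finite-index subgroup. For large $p'$, each non-zero group $\varphi_i(P_u\cap\Gamma_1)$ maps onto $\Z/p'$. So every direction at every cusp point survives, and $\mathcal A$ cuts the horospheres of $\mathcal B$ into cells of bounded diameter.

Put $m=2k+1$. Choose $c$ so that a convex set at distance $t\geq1$ from a point has visual diameter at most $ce^{-t}$, and choose $r\geq1$ with $2mce^{-r}<1$. Some $R$-ball misses $\mathcal B$ and meets at most $k$ hyperplanes of $\mathcal A$. For large $R$, volume comparison gives a point $x_0$ at distance at least $r$ from $\mathcal A$ and $\mathcal B$.

Let $V$ be the closed chamber of $\mathcal A$ containing $x_0$. Let $\mathcal O$ consist of the open half-spaces beyond the facets of $V$ and the open horoballs of $\mathcal B$ that meet $V$. Every $R$-ball meets at most $m$ members of $\mathcal O$. Indeed, it meets at most one horoball. The half-spaces coming from $\mathcal H_i$ are disjoint, so it meets at most one of them if its centre is outside $\bigcup\mathcal B$. Otherwise it meets only parallel hyperplanes of $\mathcal H_i$, and so at most two of these half-spaces.

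\emph{Clusters are small.} Fix a point $x$, and call $ce^{-t}$ the \emph{size} of a member of $\mathcal O$ at distance $t\geq1$ from $x$. We claim that a connected finite union of such members, of largest size $\varepsilon$, has visual diameter at most $2m\varepsilon$.

We use induction on the number of members. Call a member \emph{big} if its size exceeds $\varepsilon/(2m+2)$. The components of the union of the others have visual diameter at most $m\varepsilon/(m+1)$. If there were more than $m$ big members, then $m+1$ of them would lie within visual distance $(2m+1)\varepsilon$ of each other. Their points nearest to $x$ would lie in a ball of radius $2\log(2m+2)+(2m+1)c$, which is impossible for large $R$. So there are at most $m$ big members, and the visual diameter is at most $m\varepsilon+(m+1)\cdot m\varepsilon/(m+1)$. This proves the claim.

Let $O$ be a component of $\bigcup\mathcal O$ containing a half-space. By the claim, $O$ has visual diameter less than $1$ from every point at distance at least $r$. This applies to $x_0$, so the complement of $O$ contains a half-space. The stabiliser of $V$ is cocompact on $V\setminus\bigcup\mathcal B$, and the components of $\bigcup\mathcal O$ are locally finite. Hence its subgroup $J$ preserving $O$ is cocompact on $\partial O$.

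A segment with endpoints in $\partial O$ lies in $V$, and it lies within distance $r$ of $O$ by the claim. It can enter $O$ only inside a horoball, and then only for a bounded length. Thus $\partial O$ is quasiconvex, and $J$ is convex cocompact.
\end{proof}

We now apply Sageev's construction \cite{Sa}, following Bergeron and Wise \cite{BW} and Einstein and Groves \cite{EG}. The latter obtain such an action for $n=3$. We call the hyperplanes of a cube complex \emph{walls}.

\begin{prop}\label{prop:cube}
A torsion-free non-uniform arithmetic lattice $\Gamma$ acts cocompactly on a $\mathrm{CAT}(0)$ cube complex $X$ with convex cocompact wall stabilisers. Each $P_u$ is the stabiliser of a vertex $v_u$, and the action is free away from these vertices.
\end{prop}

\begin{proof}
The geodesics meeting a compact fundamental set for the thick part form a compact family. By the density of $G(\Q)$, there are $g_1,\dots,g_s\in G(\Q)$ such that the two ends of each of them have neighbourhoods on opposite sides of some $g_jO$. The $\Gamma$-translates of the $g_jO$ define a locally finite family of partitions of $\HH$, with convex cocompact stabilisers. Let $X$ be the dual cube complex.

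If two partitions cross, then the convex hulls of their frontiers meet. Pairwise intersecting convex sets pass uniformly close to a common point, and our hulls form a locally finite family within bounded distance of the thick part. So there are finitely many orbits of pairwise crossing families, and the action is cocompact (cf.\ \cite{HrW}).

A small horoball at $u$ lies on one side of every partition, and so defines a vertex $v_u$ fixed by $P_u$. The ends of the axis of a loxodromic element are separated by a partition, so such an element fixes no vertex. In particular the $v_u$ are distinct. If a non-trivial element of $P_u$ fixed a second vertex, a power of it would preserve a wall, which is impossible. The remaining assertions follow because $\Gamma$ is torsion-free.
\end{proof}

Fix such $\Gamma$ and $X$, and put $\M=\HH/\Gamma$. Choose small invariant closed horoballs $B_u$ and an equivariant map $f\colon\HH\to X$ with $f(B_u)=v_u$, sending compact sets into finite subcomplexes. The preimage of an open cube other than a vertex $v_u$ is bounded, and $f^{-1}(v_u)$ lies within bounded distance of $B_u$.

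For a wall $h$, let $U_h$ be the preimage of the union of the open cubes meeting $h$. Let $C_h$ be the closed $r$-neighbourhood of the convex hull of the limit set of its stabiliser. The \emph{crown} of $u$ is
\[
\Cr(u)=B_u\cup\bigcup_{h\text{ adjacent to }v_u}C_h .
\]
We fix $r$ so large that $U_h\subset C_h$ and $f^{-1}(v_u)\subset\Cr(u)$, that $C_h$ meets $B_u$ if $h$ is adjacent to $v_u$, and that $C_h$ meets $C_{h'}$ if $h$ crosses $h'$.

We will often use the following fact. The cubes all of whose walls lie in a given set form a locally convex subcomplex of $X$, so its components are convex.

\subsection{Admissible subgroups}

\begin{defn}
A subgroup of $\Gamma$ is \emph{wide} if it contains a finite-index subgroup of every wall stabiliser. A normal subgroup $\Delta$ is \emph{admissible} if it is wide and has no parabolics, $\Gamma/\Delta$ is virtually abelian, and any two distinct walls $h,h'$ adjacent to a common vertex satisfy:
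\begin{enumerate}
\item[(i)] $h$ is not a $\Delta$-translate of $h'$;
\item[(ii)] if $h$ crosses a $\Delta$-translate of $h'$, then $h$ crosses $h'$.
\end{enumerate}
\end{defn}

Conditions (i) and (ii) are those of special cube complexes \cite{HaW}. They pass to subgroups.

\begin{lemma}\label{lem:adm}
There is a finite-index subgroup $\Gamma'<\Gamma$ and a homomorphism $\Phi\colon\Gamma'\to\Z^d$ which is an isomorphism on every cusp group, and whose kernel is admissible in $\Gamma'$. The normal core of $\ker\Phi$ is admissible in $\Gamma$. Given finitely many convex cocompact subgroups, we may require this core to contain a finite-index subgroup of each of their conjugates.
\end{lemma}

\begin{proof}
Include representatives of the wall stabilisers among the given subgroups, and let $\mathcal C$ be the family of convex hulls of the limit sets of all their conjugates. Take a translation $\tau\in P_u$ and a rational hyperplane $\Sigma$ through $u$ not preserved by $\tau$. The members of $\mathcal C$ enter horoballs to bounded depth, so for large $j$ none of them meets both $\Sigma$ and $\Sigma'=\tau^j\Sigma$.

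Given $R$, there is a finite-index subgroup $\Gamma_1\lhd\Gamma$ such that:
\begin{itemize}
\item no two members of $\Gamma_1\Sigma$ meet a common $R$-ball centred in the thick part;
\item no member of $\Gamma_1\Sigma$ crosses a member of $\Gamma_1\Sigma'$;
\item no member of $\mathcal C$ meets hyperplanes from both orbits.
\end{itemize}
Indeed, by cocompactness these conditions exclude finitely many double and triple cosets, none containing $1$, so (S) applies.

Recording crossings of the two orbits defines a homomorphism $\Gamma_1\to\Z/2*\Z/2$. It has finite image on the stabiliser of each member of $\mathcal C$. For large $R$ the hyperplanes of the two orbits through $u$ alternate, so a power of $\tau$ has image of infinite order. On a subgroup of index two we obtain a homomorphism to $\Z$ which kills those stabilisers and is non-zero on a power of $\tau$.

Finitely many such homomorphisms and their conjugates, restricted to a common normal subgroup $\Gamma'$ of finite index, are jointly injective on every cusp group. Then $d$ generic integral combinations of them give a map $\Phi$ whose kernel is wide and has no parabolics.

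Each wall of $X/\ker\Phi$ is finite, and $\ker\Phi$ acts freely. So only finitely many $\Gamma'$-orbits of pairs of adjacent edges violate (i) or (ii). Each violation comes from finitely many double cosets of wall stabilisers not containing $1$, and by (S) we remove them by shrinking $\Gamma'$. Next replace $\Gamma'$ by $\Phi^{-1}(a\Z^d)$ and $\Phi$ by $\Phi/a$, where $a\Z^d$ lies in the image of every cusp group. Finally, the normal core is an intersection of finitely many conjugates of $\ker\Phi$, which gives the other assertions.
\end{proof}

\subsection{Covers made of sheets}
Let $\Delta$ be admissible, and put $S=\HH/\Delta$ and $Q=\Gamma/\Delta$. A \emph{label} $s$ is a $\Delta$-orbit of walls. The corresponding open sets $U_s\subset S$ are relatively compact and locally finite. The group $Q$ acts on the labels with finite stabilisers and finitely many orbits. Let $W$ be the right-angled Coxeter group generated by the labels, where two labels commute if they have crossing representatives.

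A $W$-set $\X$ defines a cover of $X/\Delta$: an edge from $a$ to $b$ with label $s$ lifts to edges from $(a,x)$ to $(b,xs)$. Let $S[\X]\to S$ be its pull-back by $f$. For each $x\in\X$ this cover contains a copy of $S\setminus U(x)$, where $U(x)=\bigcup_{xs\neq x}U_s$. We call this copy the \emph{sheet} $x$. Different sheets are disjoint.

A \emph{spare end} of a cover of $\M$ is a copy of $(\HH/\Delta')\setminus C$, where $\Delta'<\Gamma$ is commensurable with $\Delta$ and $C$ is compact. We say that it is \emph{modelled on} $\HH/\Delta'$ and has \emph{core} $C$. Whenever $C$ embeds in a manifold, we may replace the spare end by the complement of $C$ in that manifold.

The next lemma is a form of the canonical completion of Haglund and Wise \cite{HaW}.

\begin{lemma}\label{lem:complete}
Let $K<\Gamma$ act cocompactly on a convex subcomplex $Y\subset X$. Then $f^{-1}(Y)/K$ embeds in a cover $\M_Y$ of $\M$ which is the union of a compact set and one sheet $(S\setminus U(y))/K_y$ for each vertex $y$ of $Y/K$. Here $U(y)$ is the union of the $U_s$ over the edges of $Y$ at $y$. The set $f^{-1}(Y)/K$ meets this sheet in the image of $f^{-1}(y)$.
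\end{lemma}

\begin{proof}
Let a label $s$ move a vertex of $Y$ along its edge in $Y$ with label $s$, and fix the vertex if there is no such edge. The edge is unique by (i). By (ii) and convexity, two adjacent edges of $Y$ with commuting labels span a square of $Y$. So this is an action of $W$ on the vertex set $Y^0$.

The group $K$ acts diagonally on $S[Y^0]$. The action is free and proper, because each $K_y$ injects into $Q$. Put $\M_Y=S[Y^0]/K$. The map $y\mapsto(\Delta y,y)$ embeds $Y$ equivariantly in the cover of $X/\Delta$. Since $\Delta$ acts freely on $X$, it pulls back to an embedding of $f^{-1}(Y)$. Every edge of $Y$ changes the second coordinate, which gives the last assertion.
\end{proof}

\begin{cor}\label{cor:complete}
Let $\Gamma'<\Gamma$ be wide. Let $A\subset\HH/\Gamma'$ be compact and disjoint from the images of the crowns of the parabolic fixed points of $\Gamma'$. Then $A$ embeds, over $\M$, in a cover which is the union of a compact set and finitely many spare ends modelled on $S$.
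\end{cor}

\begin{proof}
Only finitely many walls $h$ of $X/\Gamma'$ have $U_h\cap A\neq\emptyset$. They are finite, and none is adjacent to a vertex with non-trivial stabiliser. So $f(A)$ lies in a finite locally convex subcomplex containing no such vertex. Apply Lemma~\ref{lem:complete} to lifts of its components.
\end{proof}

Our second construction moves the cusps away from each other.

\begin{lemma}\label{lem:isolate}
For every compact $L\subset S$ there is a $W$-set $\X$, with a compatible action of $Q$ fixing an element $*$, such that:
\begin{enumerate}
\item each label moves finitely many elements, and each $x\neq*$ is moved by a finite non-empty set of labels;
\item if a path in a $Q$-translate of $L$ joins two different horoballs of $S$, then its lift starting in the sheet $*$ does not end in that sheet.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ be a finite set of labels which meets every $Q$-orbit and contains each $s$ with $U_s\cap L\neq\emptyset$. Consider the pairs $(g,v)$, where $g\in Q$ and $v$ is a cusp vertex of $X/\Delta$ adjacent to a label in $gT$. For such a pair, let the labels in $gT$ move the vertices of $X/\Delta$ along edges as in Lemma~\ref{lem:complete}, and let the other labels act trivially. The orbit $Z_{g,v}$ of $v$ is a finite $W$-set with base point $v$. Let $*$ be the base point of $\prod Z_{g,v}$. The \emph{support} of an element of this product is the set of indices where it differs from $*$.

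For a label $s$, let $I_s$ be the set of indices $(g,v)$ such that some label of $gT$ equals or crosses a label lying with $s$ in a common translate of $T$. This set is finite, and each index lies in finitely many $I_s$. Let $s$ act diagonally on the elements supported in $I_s$, and trivially on the others. If $t$ equals or commutes with $s$, then $t$ changes only coordinates in $I_s$, and so preserves the property of being supported in $I_s$. Hence we have an action of $W$. Let $\X$ be the orbit of $*$. Then (1) holds.

Take a path in $gL$ as in (2). Its image under $f$ is homotopic to an edge path with labels in $gT$, from a cusp vertex $v$ to another one $v'$. Starting from $*$, these labels change only coordinates lying in $I_s$ for all $s\in gT$. So each of them acts diagonally, and the coordinate $(g,v)$ ends at $v'\neq v$.
\end{proof}

We write $\widehat S=S[\X]$, and call the horoballs in the sheet $*$ the \emph{main} horoballs. By (1), the other sheets have finite stabilisers and form finitely many $Q$-orbits. Thus $\widehat S/Q$ is the union of a compact set, one copy of each cusp of $\M$, and finitely many spare ends. Also, over a compact subset of $S$ every component of $\widehat S$ has finite degree.

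\section{Cancelling cusps}\label{sec:cancel}

\subsection{Common cusp neighbourhoods}
For each component of the manifolds $\M_i$ of Theorem~\ref{thm:cancel}, fix data $\Gamma_i$, $X_i$, $f_i$, $\Delta_i$, $S_i$, $Q_i$ as above. The notation suppresses the component.

\begin{prop}\label{prop:common}
There are covers $\M_i'\to\M_i$, each the union of a compact set, one copy of each cusp of $\M_i$, and finitely many spare ends, with the following property. The crowns of the cusps of $\M_1'$ have disjoint images, and the union $\mathcal N$ of these images embeds in $\M_2'$ as a neighbourhood of the corresponding cusps.
\end{prop}

\begin{proof}
\emph{Step 1: separating the crowns.} Apply Lemma~\ref{lem:isolate} to $S_i$, with $L$ so large that any two intersecting images of sets $C_h$ lie in a translate of $L$. Then the crowns of different main horoballs have disjoint images in $\widehat S_i$. Put $\widehat\M_i=\widehat S_i/Q_i$, and choose its spare ends disjoint from the crowns.

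Since $Q_i$ is residually finite, the cores of these ends embed in finite covers of $\M_i$. Replacing the spare ends accordingly, we obtain a finite cover $\M_i^\flat$ containing the same crowns.

\emph{Step 2: a common neighbourhood.} Fix a pair of corresponding cusps, and position them as in Lemma~\ref{lem:match}, with common group $P=P_\infty$. Let $\Gamma_i^\flat\supset P$ be the group of the component of $\M_i^\flat$ containing this cusp. By Lemma~\ref{lem:adm}, the lattice $\Gamma_1^\flat\cap\Gamma_2^\flat$ has a subgroup $\Delta^*$ which is admissible for $X_1$ and wide for $X_2$.

Apply Lemma~\ref{lem:isolate} to $S^*=\HH/\Delta^*$, with a set $L$ specified below. Let $Z=\HH/\Lambda$ be the component of the resulting cover that contains the main horoball at $\infty$. The group $\Lambda$ is normalised by $P$, and is wide for both complexes.

Let $N\subset Z$ be the image of the crown of $\infty$ for $X_1$. Write $N=B\cup PD$ as follows. The horoball $B$ is small enough to be collapsed by both $f_i$. The compact connected set $D$ meets $B$, and is the image of finitely many sets $C_h$ and a compact piece of $B_\infty$.

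Let $T_i$ be the finite set of walls $h$ of $X_i/\Lambda$ with $U_h\cap D\neq\emptyset$. Consider the cubes all of whose walls lie in $PT_i$, and let $Y_i$ be the component of $v_\infty$ in this subcomplex. It is $P$-cocompact and contains $f_i(N)$.

We claim that $P$ acts freely on $Y_i\setminus\{v_\infty\}$. A point with non-trivial stabiliser is a cusp vertex. Its horoball has infinite stabiliser, so it is a main horoball. The vertex is adjacent to a wall of $PT_i$. Hence its horoball is joined to $B$ by a path within bounded distance of a $P$-translate of $D\cup C_h$, where $C_h$ meets $D$. The projections of these sets to $S^*$, and the bound, do not depend on $L$. So for large $L$, Lemma~\ref{lem:isolate}(2) shows that the vertex is $v_\infty$.

\emph{Step 3: inserting the neighbourhood.} Lift $Y_i$ to a convex subcomplex $Y\subset X_i$, with stabiliser $K$ in $\Lambda P<\Gamma_i^\flat$. Then $N/P$ embeds in $f_i^{-1}(Y)/K$. Apply Lemma~\ref{lem:complete} to $\Gamma_i^\flat$ and its admissible subgroup $\Delta_i\cap\Gamma_i^\flat$, and put $S_i^\flat=\HH/(\Delta_i\cap\Gamma_i^\flat)$. We obtain a manifold $\M_Y\supset N/P$. By the claim, all its sheets but one are spare ends. The exception is $(S_i^\flat\setminus U(v_\infty))/P$.

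Both $U(v_\infty)$ and the part of $N$ in this sheet lie in the image of the crown of $\infty$ for $X_i$. This crown has the same image in $S_i^\flat/P$ as in $\widehat\M_i$. Indeed, two of its points are identified in $\M_i^\flat$ exactly when they are identified in $\widehat\M_i$. By Step 1 this means that their images in $\widehat S_i$ differ by an element of $P$, and then so do their images in $S_i^\flat$.

We may therefore discard the part of the exceptional sheet outside the crown, and attach the part of $\widehat\M_i$ outside the crown instead. Since the crowns in $\widehat\M_i$ are disjoint, this can be done for all pairs of corresponding cusps at once. The results are the covers $\M_i'$.
\end{proof}

\subsection{Closed manifolds}

\begin{thm}\label{thm:closed}
A compact set $A$ as in Corollary~\ref{cor:complete} embeds in a closed hyperbolic manifold. If $\M$ is oriented, then so is this manifold, compatibly with $A$.
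\end{thm}

We will find two compact manifolds $A_1$ and $A_2$ with the same boundary. We embed $A_1$ in a manifold with spare ends and then substitute $A_2$, which is large enough to contain all their cores.

\begin{proof}
It suffices to embed the cores produced by Corollary~\ref{cor:complete}. Apply that corollary first with the normal core in Lemma~\ref{lem:adm}, and then again with $\Gamma'$ and $\ker\Phi$. This reduces us to the case where $\Phi$ is defined on $\Gamma$, $\Delta=\ker\Phi$ and $A\subset S$.

Let $\M$ have $k$ cusps. Each manifold $S/\lambda\Z^d$ also has $k$ cusps, with sections similar to those of $\M$. Fix a continuous $\Z^d$-equivariant map $\pi\colon S\to\R^d$, and use the same letter for its lift to $\HH$. All distances and sizes in this proof are measured after applying $\pi$. Let $\Sigma_\lambda\subset\R^d$ be the set of points with some coordinate in $\lambda\Z$.

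\emph{Two fillings.} Fix an integer $\mu\geq2$, to be chosen later. Perform the construction of Proposition~\ref{prop:common} for $\M_1=\M$ and $\M_2=S/\mu\Z^d$. Use the same $X$, $f$ and $\Delta$ for both, and match the cusps by rational dilations of ratio $\mu$.

We now repeat the construction for the covers $S/\lambda Q_i$, with $\lambda$ large, but only near the \emph{seam}. The seam is $\Sigma_\lambda$ for $i=1$ and $\Sigma_{\mu\lambda}$ for $i=2$. Constants implied by $O(\cdot)$ may depend on $\mu$, but not on $\lambda$. Take large constants $w\ll w'$, independent of $\lambda$.

In Step 1, let only the labels within distance $w'$ of the seam act on $\X$. Discard the sheets that no longer move, and divide by $\lambda Q_i$. There remain $O(\lambda^{d-1})$ spare ends. The new cover agrees with $\widehat S_i/\lambda Q_i$ along the crowns up to distance $w'-O(1)$ from the seam. Its sheet $*$ contains all of $S/\lambda Q_i$ beyond distance $O(1)$ from the seam. We keep the groups $\Gamma_i^\flat$ and $\Lambda$ unchanged.

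In Step 2, let $\Pi$ be the set of elements of $P=\Z^d$ within distance $w$ of $\Sigma_\lambda$. Replace $N$ by $N_\lambda=B\cup\Pi D$, the set $PT_i$ by $\Pi T_i$, and $P$ by $\lambda P$. The new complex lies in $Y_i$ and has $O(\lambda^{d-1})$ orbits of vertices.

In Step 3, both $U(v_\infty)$ and the part of $\Pi D$ in the exceptional sheet now lie within a bounded distance of the seam, independent of $w'$. For large $w'$ we can thus make the same replacement, using only $B_\infty$ and the part of the crown near the seam. This adds $O(\lambda^{d-1})$ spare ends.

All the cores can be taken from the finite list of those in the original construction. By Corollary~\ref{cor:complete}, we can exchange each spare end modelled on $S_i^\flat$ for a compact set and $O(1)$ spare ends modelled on $S$. Shrinking the horoballs $B$, and enlarging $D$ accordingly, does not change the cores. So we may assume that these horoballs, viewed in $S$ for either value of $i$, miss all the cores and $A$.

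The $O(\lambda^{d-1})$ cores have disjoint translates in the untouched part of the sheet $*$, within distance $O(1)$ of the seam. Remove these translates and the spare ends, and glue the resulting boundaries.

We obtain finite covers $\M_1'$ and $\M_2'$ of $\M$ with $k$ cusps each, and both contain the same $k$ cusp neighbourhoods $N_\lambda/\lambda P$. Let $A_1$ and $A_2$ be their compact complements. Looking at a cusp shows that $\M_1'$ has degree $\lambda^d$. For large $\lambda$, the manifold $A_2$ contains the part of $S$ over a cube of side $\mu\lambda/2$, with the horoballs $B$ removed. Because of the dilations, these horoballs are smaller in $S$ for $i=2$ than for $i=1$.

\emph{Embedding $A_1$.} Let $\Gamma''$ be the group of $\M_1'$, and let $u$ be one of the $k$ cusp points used above. Assign to the edges $e$ at $v_u$ positions $\xi(e)\in\R^d$, equivariantly under $P_u$. There is $w_0$, independent of $\mu$ and $\lambda$, such that $\pi(C_h)$ lies within distance $w_0$ of $\xi(e)$, where $h$ is the wall of $e$. We take $w$ so large that $N_\lambda$ contains the image of all points of $\Cr(u)$ within distance $5w_0$ of $\Sigma_\lambda$.

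For every edge $e$ at $v_u$ with $\xi(e)$ within distance $3w_0$ of $\Sigma_\lambda$, delete from $X$ the open cubes meeting its wall. The remaining edges at $v_u$ are distributed among the components of $\R^d\setminus\Sigma_\lambda$. Two of them that span a square are at distance at most $2w_0$, and so belong to the same component. Split $v_u$ into one vertex for each component. Doing all this $\Gamma''$-equivariantly gives a complex $X^-$ with a free cocompact $\Gamma''$-action and a local isometry to $X$. Each component of $X^-$ is thus a convex subcomplex of $X$.

On the preimage of $A_1$, the map $f$ avoids the deleted cubes. It lifts continuously to $X^-$: send a point $z\in f^{-1}(v_u)$ to the vertex given by the component containing $\pi(z)$. Lemma~\ref{lem:complete} now embeds $A_1$ in the compact part of a manifold $\mathcal L$ which has one spare end, modelled on $S$, for each vertex of $X^-/\Gamma''$.

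There are $k$ split vertices, and their cores have size at most $\lambda+2w_0$ in each coordinate. There are at most $c_0\lambda^d$ other vertices, and their cores have size at most $c_1$. Here $c_0$ and $c_1$ depend only on $\Gamma$, $X$, $f$ and $\pi$. Up to a slight thickening, the cores avoid the horoballs $B$ for $i=1$. Hence, for large $\lambda$, the cores and $A$ have disjoint translates over a cube of side $c_2\lambda$, where \emph{$c_2$ does not depend on $\mu$}.

\emph{Closing up.} Choose $\mu>2c_2$, and then choose $\lambda$ large. Replace $A_1$ by $A_2$ in $\mathcal L$. The piece $A_2$ contains disjoint copies of $A$ and of all the cores. Remove these copies of the cores and the spare ends of $\mathcal L$, and glue the boundaries. The result is a closed hyperbolic manifold containing $A$. In the oriented case, all the gluings respect orientations.
\end{proof}

If $\Gamma<G(\Z)$, all gluing maps in this proof lie in $G(\Q)$. Hence \emph{$G(\Q)$ contains a cocompact lattice of $G$, for every $n\geq3$}.

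\subsection{Proof of Theorem~\ref{thm:cancel}}
Take $\M_1'$, $\M_2'$ and $\mathcal N$ from Proposition~\ref{prop:common}. The groups of the components of $\M_1'$ are wide. Indeed, an infinite-sheeted lift of the compact quotient of some $C_h$ would go arbitrarily far into a spare end, where all such lifts are compact and of bounded diameter. Moreover, spare ends contribute no parabolics.

Let $A$ be obtained from $\M_1'$ by removing $\mathcal N$ and the spare ends. By Theorem~\ref{thm:closed}, it embeds in a closed manifold. Take the complement of $A$ there, and attach the cores to the boundary components that come from spare ends. We obtain a compact hyperbolic manifold which agrees with $\mathcal N$ near its boundary.

Substitute this manifold for $\mathcal N$ in $\M_2'$. By Theorem~\ref{thm:closed} again, the core of each spare end of $\M_2'$ embeds in a closed manifold, so that end can be replaced by a compact piece. What remains is the union of a compact set and the cusps with section $\E$. It is therefore complete and of finite volume, and it is oriented in the oriented case. \qed

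\section{Colouring right-angled polyhedra}\label{sec:colour}

Let $\GG$ be the free abelian group on the similarity classes of closed connected flat $d$-manifolds, modulo the elements $\partial\M$ with $\M$ arithmetic. Define $\GG^+$ in the same way from oriented manifolds. By Theorem~\ref{thm:cancel}, a flat manifold whose class in $\GG$ vanishes is the full cusp section of a hyperbolic manifold, and likewise for $\GG^+$ with orientations. We write $\overline\E$ for $\E$ with the opposite orientation. In $\GG$ orientations are ignored, so that $\overline\E=\E$.

We call a flat manifold \emph{rectangular} if each component is similar to $(\R^d,q)/P$, with $q$ diagonal and integral and $P<\Q^d\rtimes\{\pm1\}^d$. Commuting involutions can be diagonalised over $\Q$ in an orthogonal basis. So every flat manifold whose holonomy is an elementary abelian $2$-group has a rectangular metric, and every arithmetic cusp section with such holonomy is rectangular.

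\subsection{The polyhedra}
Let $q$ be diagonal. For $1\le i\le d$, let $s_i\in G(\Z)$ change the sign of $x_i$. Let $s_0$ exchange $y$ and $z$, so that it is the inversion in the unit sphere. Let $D$ be either $\langle s_1,\dots,s_d\rangle$ or $\langle s_0,\dots,s_d\rangle$. Put $\Gamma=\Gamma(3)\rtimes D$, where $\Gamma(3)$ is the principal congruence subgroup, which is torsion-free.

Every reflection in $\Gamma$ is congruent modulo $3$ to some $s_i$, and we call $i$ its \emph{type}. Finite subgroups of $\Gamma$ inject into $D$, so two intersecting mirrors are orthogonal and have different types. The mirrors thus cut $\HH$ into right-angled polyhedra. Let $\PP$ be the one whose section at $\infty$ is a box $\prod[0,m_i]$; the $m_i$ are rational. Denote its facets in $x_i=0$ and $x_i=m_i$ by $F_i^-$ and $F_i^+$. Both have type $i$. Their reflections $s_i^\pm$ generate a group $W_\infty$.

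Let $R$ be the group generated by all reflections in $\Gamma$, and let $\Theta_0$ be the stabiliser of $\PP$ in $\Gamma(3)$. It is cocompact on the thick part of $\PP$, and it is geometrically finite, as are its facet stabilisers. For every finite-index $\Theta<\Theta_0$, the group $R\rtimes\Theta$ has finite index in $\Gamma$.

\begin{lemma}\label{lem:theta}
Given finitely many facets of $\PP$, we can choose $\Theta$ so that they lie in distinct $\Theta$-orbits and either one of the following holds.
\begin{enumerate}
\item[(a)] For a given $i$, a cusp point lying on $\Theta$-translates of both $F_i^-$ and $F_i^+$ is a $\Theta$-translate of $\infty$.
\item[(b)] A cusp point lying on $\Theta$-translates of all of $F_1^-,\dots,F_d^-$ is a $\Theta$-translate of $\infty$ or $0$. The second case does not occur if $s_0\in D$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (S), we may first replace $\Theta_0$ by a finite-index subgroup that separates the given facets.

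(a) Let $K^\pm<\Theta_0$ be the stabiliser of $F_i^\pm$. The elements $\theta$ for which $\theta F_i^+$ shares a cusp point with $F_i^-$ form finitely many double cosets $K^-\theta K^+$. Choose a finite-index $\Lambda\lhd\Theta_0$ such that $\Lambda K^-K^+$ misses all of them except $K^-K^+$. Put $\Theta=\Lambda K^-\cap\Lambda K^+$. If such a $\theta$ lies in $\Theta$, then $\theta=k^-k^+$ with $k^\pm\in K^\pm$. It follows that $k^-\in\Theta$, and the common point is $k^-\infty$.

(b) Denote closure in the profinite completion of $\Gamma$ by a bar. For geometrically finite $K$ and $L$ we have $\overline K\cap\overline L=\overline{K\cap L}$, by an argument of Minasyan \cite{Min}. Namely, let $x\in\overline K\cap\overline L$, and let $K'<K$ have finite index and contain $K\cap L$. If $x\in k\overline{K'}$ with $k\in K$, then $k\in LK'$ by (S), so $k\in K'$. Thus $x$ lies in every $\overline{K'}$, and hence in $\overline{K\cap L}$. Using (S) and induction, we conclude that finitely many cosets of geometrically finite subgroups intersect whenever their closures do.

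Let $K_i$ be the stabiliser of $F_i^-$. The tuples $(\theta_1F_1^-,\dots,\theta_dF_d^-)$ with a common cusp point form finitely many $\Theta_0$-orbits. Outside the orbit of $(F_1^-,\dots,F_d^-)$ we have $\bigcap\theta_iK_i=\emptyset$. So there is a finite-index $\Lambda\lhd\Theta_0$ with $\bigcap\theta_iK_i\Lambda=\emptyset$ for all such tuples. Put $\Theta=\bigcap K_i\Lambda$.

If all $\theta_i$ lie in $\Theta$, then $1\in\bigcap\theta_iK_i\Lambda$. So the tuple is $\theta(F_1^-,\dots,F_d^-)$, where $\theta\in\bigcap\theta_iK_i\subset\Theta$. The only possible common ideal points of the $F_i^-$ are $\infty$ and $0$, and the mirror of $s_0$ separates them.
\end{proof}

We use a variant of the colourings of \cite{DJ,FKS}. A \emph{colouring} assigns to the facets of $\PP$ involutions of a finite set $\X$, in a $\Theta$-invariant way, so that the colours of any $j$ facets with a common point define a free action of $(\Z/2)^j$. Letting $\Theta$ act trivially makes $\X$ into an $(R\rtimes\Theta)$-set on which finite subgroups act freely. The associated cover of $\HH/(R\rtimes\Theta)$ is an arithmetic manifold. A sign function on $\X$ which is reversed by every colour orients it.

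Let $u$ be a cusp point of $\PP$. Its stabiliser in $R\rtimes\Theta$ is generated by elements of $\Theta$ and the reflections in the facets through $u$. So the union $\E_u$ of the cusp sections over $u$ depends only on the action of the colours of these facets, and is additive in $\X$. Summing over the $\Theta$-orbits of cusp points, we have
\begin{equation}\label{eq:rel}
[\E_\infty]=-\sum_{u\neq\infty}[\E_u].
\end{equation}

\begin{lemma}\label{lem:hol}
A manifold covering a cusp section of $\HH/\Gamma$ is rectangular. If the image of its group in $D$ has trivial $s_0$- and $s_i$-coordinates for some $i\geq1$, then its first Betti number is positive.
\end{lemma}

\begin{proof}
Represent the cusp point by a primitive isotropic vector $u$. The holonomy is the action on the lattice $u^\perp/u$. It factors through $D$, because an integral matrix of finite order which is trivial modulo $3$ is trivial. This gives the first assertion.

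In the second case, the fixed space in $\mathbb F_3^{\,d+2}$ has dimension at least $3$. Since $D$ is a $2$-group, averaging shows that the holonomy fixes a non-zero vector of $u^\perp/u$ modulo $3$, and hence also over $\Q$.
\end{proof}

\subsection{Stretching a flat manifold}
Let $\E=(\R^d,q)/P$ be rectangular. After rescaling, $P$ lies in the reflection group of the box $\prod[0,2m_i]$, so $\E$ is tiled by a finite set $\mathcal Y$ of such boxes. For $\lambda\in\Z_{>0}^d$, let $\E(\lambda)$ be obtained by stretching the $i$-th coordinate by $\lambda_i$. It is tiled by copies of $\prod[0,m_i]$, which form the $W_\infty$-set
\[
\X(\lambda)=\mathcal Y\times\prod_i\{1,\dots,2\lambda_i\}.
\]
In the $i$-th factor, $s_i^+$ exchanges $2j-1$ and $2j$, while $s_i^-$ exchanges $2j$ and $2j+1$. At the two end values, $s_i^-$ acts on $\mathcal Y$ by passing to an adjacent box. Finite subgroups of $W_\infty$ act freely, and an orientation of $\E$ gives a sign function.

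Let $W_i^\pm$ be generated by all the generators of $W_\infty$ except $s_i^\mp$. With the other $\lambda_j$ fixed, we have the following decompositions, which respect signs.
\begin{itemize}
\item As a $W_i^+$-set, $\X(\lambda)$ consists of $\lambda_i$ copies of a fixed set.
\item As a $W_i^-$-set, it consists of $\lambda_i-1$ copies of a fixed set $\mathcal Z$, and two fixed end sets.
\end{itemize}
Suppose that the holonomy fixes the $i$-th coordinate vector. Then translation by $2m_i$ in that direction acts on $\E(\lambda)$, and identifies the layers of boxes along consecutive levels $x_i\in2m_i\Z$. Modulo the period $4\lambda_im_i$, each end set corresponds to one level, and $\mathcal Z$ to two. So in this case the two end sets together form one more copy of $\mathcal Z$.

We write $\iota$ for the involution of $\X(\lambda)\times\{\pm\}$ that exchanges the two copies, and we give these copies opposite signs.

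\begin{lemma}\label{lem:betti}
If $\E$ is connected and rectangular with $b_1(\E)>0$, then $[\E]+[\overline\E]=0$ in $\GG$, and also in $\GG^+$ if $\E$ is oriented.
\end{lemma}

\begin{proof}
Take $s_0\notin D$, fix $i$, and use Lemma~\ref{lem:theta}(a), with the facets $F_j^\pm$ in distinct orbits. Colour the orbits of $F_i^\pm$ by $s_i^\pm$, and the other facets of type $i$ by $\iota$. For $j\neq i$, colour the orbit of $F_j^-$ by $s_j^-$, and the other facets of type $j$ by $s_j^+$. Let the colours act on $\X(\lambda)\times\{\pm\}$.

The left-hand side of \eqref{eq:rel} is $y(\lambda)=[\E(\lambda)]+[\overline{\E(\lambda)}]$. At every other cusp point, the colours lie in $W_i^+\times\langle\iota\rangle$ or in $W_i^-\times\langle\iota\rangle$. By the decompositions above, $y$ is an affine function of $\lambda_i$. It is linear in $\lambda_i$ if the holonomy fixes the $i$-th coordinate vector.

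This holds for every $i$, and some coordinate vector is fixed because $b_1>0$. So $y$ is a polynomial of degree at most $d$ without constant term. Put $\psi(t)=y(t,\dots,t)$. Then $\psi(0)=0$, while $\psi(t)=\psi(1)$ for all integers $t\geq1$ by similarity. Therefore
\[
0=\sum_{t=0}^{d+1}(-1)^t\binom{d+1}{t}\psi(t)=-\psi(1).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:rel}
Let $\E$ be rectangular.
\begin{enumerate}
\item We have $2[\E]=0$ in $\GG$, and $[\E]+[\overline\E]=0$ in $\GG^+$ if $\E$ is oriented.
\item If $\E$ has a free isometric involution $\sigma$ with rectangular quotient, then $[\E]=0$ in $\GG$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We may assume that $\E$ is connected. Take $s_0\in D$ and use Lemma~\ref{lem:theta}(b), again with the $F_i^\pm$ in distinct orbits. For $i\geq1$, colour the orbit of $F_i^-$ by $s_i^-$ and the other facets of type $i$ by $s_i^+$. Colour the facets of type $0$ by $\iota$. Let the colours act on $\X(2,\dots,2)\times\{\pm\}$, so that $\E_\infty$ is similar to $\E\sqcup\overline\E$.

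At any other cusp point $u$, the colours lie in some $W_i^+\times\langle\iota\rangle$. Under this group our set splits into two isomorphic halves, so $\E_u=\E'\sqcup\E'$. Exchanging $+$ and $-$ is an orientation-reversing isometry of $\E'$. An element fixing a point of our set involves each of $s_i^+$ and $\iota$ an even number of times. By Lemma~\ref{lem:hol}, every component of $\E'$ is thus rectangular with $b_1>0$. Lemma~\ref{lem:betti} gives $[\E_u]=[\E']+[\overline{\E'}]=0$, and we conclude by \eqref{eq:rel}.

(2) We may assume that $\E/\sigma$ is connected. Tile it as above and lift the tiling to $\E$. Then $\sigma$ acts on $\mathcal Y$ and commutes with $W_\infty$ on $\X(2,\dots,2)$. Use the previous colouring on this set, with $\sigma$ in place of $\iota$. The freeness condition holds because $\E/\sigma$ is a manifold. Now $\E_\infty$ is similar to $\E$. Every other $\E_u$ again consists of two copies of a rectangular manifold, and so vanishes in $\GG$ by (1).
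\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Choose a rectangular metric on $\E$, lifted from the quotient in case (2). Apply Proposition~\ref{prop:rel} and Theorem~\ref{thm:cancel}, and take a non-compact component.
\end{proof}

\section{Constructing the one-cusped manifold}\label{sec:construct}

We now find a colouring for which one cusp section is a Hantzsche--Wendt manifold, and the remaining sections carry free involutions.

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Let $d=n-1\geq3$ be odd, and let $V$ be the $\mathbb F_2$-vector space with basis $a_1,\dots,a_d,\sigma$. Its elements act on $\X=V$ by translations. For $1\leq i\leq d$ put
\[
b_i=a_i+a_{i-1}+\sigma,\qquad c_i=a_i+i\sigma,
\]
where $a_0=a_d$. Also put $c_0=c_d+\sigma=a_d$. Then $c_0,\dots,c_d$ is a basis of $V$, and $b_i=c_i+c_{i-1}$ for $1\leq i\leq d$.

Take $q=\sum x_i^2$ and $s_0\notin D$. Use Lemma~\ref{lem:theta}(b), with all facets through $\infty$ or $0$ in distinct orbits. Colour the orbit of $F_i^-$ by $b_i$, the orbit of $F_i^+$ by $a_i$, and all other facets of type $i$ by $c_i$.

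Consider a non-empty family of colours of distinct types whose sum lies in $\langle\sigma\rangle$. A colour of type $i$ contributes $a_i$, which only $b_{i+1}$ can cancel, with indices modulo $d$. So the family is $\{b_1,\dots,b_d\}$, and its sum is $d\sigma=\sigma\neq0$. Thus colours of distinct types are linearly independent, and we do have a colouring.

The section $\E_\infty$ is connected, since the $a_i$ and $b_i$ span $V$. Consider an element of $W_\infty$ which involves $s_i^+$ and $s_i^-$ with parities $\alpha_i$ and $\beta_i$. It lies in $\pi_1(\E_\infty)$ if and only if
\[
\alpha_i+\beta_i=\beta_{i+1}\ \text{ for all } i,\qquad \sum_i\beta_i=0.
\]
Its linear part multiplies $x_i$ by $(-1)^{\alpha_i+\beta_i}$. So the holonomy consists of all even sign changes, and $\E_\infty$ is a Hantzsche--Wendt manifold.

The group $V$ acts on every $\E_u$. A vector acts freely unless it is a sum of colours of intersecting facets through $u$. If $u$ is not a translate of $\infty$ or $0$, then some $b_i$ does not occur at $u$, so $\sigma$ acts freely. At $0$ only the colours $b_i$ and $c_i$ occur. In a non-empty sum of such colours of distinct types, with largest type $j\geq1$, the basis vector $c_j$ has coefficient $1$. So $c_0$ acts freely on $\E_0$.

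The quotients by these involutions are rectangular by Lemma~\ref{lem:hol}. By Proposition~\ref{prop:rel}(2) and \eqref{eq:rel}, we obtain $[\E_\infty]=0$ in $\GG$. Theorem~\ref{thm:cancel} now gives a hyperbolic manifold $\M$ with $\partial\M=\E_\infty$.
\end{proof}

\subsection{Orientability and other sections}
We have not shown that $\M$ can be chosen orientable. For $n\equiv2\pmod4$, an orientable example would have odd Euler characteristic: coning off its cusp gives an oriented rational homology manifold of dimension $n$, whose Euler characteristic is even.

We also leave open whether every Hantzsche--Wendt manifold, or more generally every flat manifold, is the section of a one-cusped manifold. By Theorem~\ref{thm:cancel}, it would suffice to show that its class in $\GG$ vanishes for some flat metric. For rectangular manifolds, Proposition~\ref{prop:rel} shows that this class has order at most two.

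\end{document}
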